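# Stability manifolds of abelian varieties and stable polynomials

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Bridgeland stability manifold of every complex abelian variety is contractible. The same holds for every smooth projective variety with finite Albanese morphism. For a very general polarized abelian variety of any dimension $n$, we show that the whole manifold is $\mathbb C\times\mathrm{Sym}^n\mathbb H$, where $\mathbb H$ is the upper half-plane. We also determine it for all products of pairwise non-isogenous elliptic curves. We deduce Chunyi Li's conjecture for all polarized abelian varieties and for $\mathbb P^n$, with sharp Bogomolov–Gieseker inequalities in every degree.

## 1. Introduction

Varieties are smooth, connected and projective over $\mathbb C$. We write $\mathrm{Stab}(X)$ for the space of stability conditions on $D^b(X)$ with the support property for the full lattice $K_{\rm num}(X)$.

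Following Kontsevich, Haiden [H] conjectured a description of the stability manifold of a rational symplectic $2n$-torus. It should be the universal cover of the domain $\mathcal U^+(n)$ of positively oriented primitive $n$-forms that vanish on no Lagrangian subspace. The mirror statement concerns $E^n$, for an elliptic curve $E$ without complex multiplication.

The conjecture makes two predictions that make sense for any abelian variety. First, the stability manifold is contractible. Second, its central charges are cut out by non-vanishing on semihomogeneous bundles (the mirrors of linear Lagrangian tori) and their limits. We prove the first for all abelian varieties, and the second for very general ones, in every dimension.

**Theorem A.** *Let $X$ have finite Albanese morphism. A point of $\mathrm{Stab}(X)$ is determined by its central charge and the phase of the skyscraper sheaves. The manifold $\mathrm{Stab}(X)$ is contractible, and in particular connected.*

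Put $\Delta_R=\{\operatorname{Im}x\le R\}\cup\{\infty\}\subset\mathbb P^1$ and $\Delta=\Delta_0$. For $\mathbf n=(n_1,\dots,n_k)$, regard a polynomial of degree at most $n_j$ in $x_j$ as a section of $\mathcal O(n_1,\dots,n_k)$ on $(\mathbb P^1)^k$. Let $\mathcal L(\mathbf n)$ be the set of those with no zero on $\Delta^k$. These are the strictly *stable* polynomials.

Let $X$ be an abelian variety with an isogeny to $X_1\times\dots\times X_k$, where $\dim X_j=n_j$. Let $H_j$ be the pull-back of an ample class on $X_j$. The case $k=1$ is an arbitrary polarized abelian variety. Let $v:K_{\rm num}(X)\to\Lambda$ be the quotient that records the numbers $\int H_1^{a_1}\cdots H_k^{a_k}\,\mathrm{ch}$. A homomorphism $Z:\Lambda\to\mathbb C$ is the same as a polynomial
$$p_Z(x)=Z\big(e^{x_1H_1+\dots+x_kH_k}\big)$$
of multidegree at most $\mathbf n$. Let $\Sigma\subset\Lambda_{\mathbb R}$ be the closure of the set of real multiples of $v(e^{\sum x_jH_j})$, $x\in\mathbb R^k$.

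**Theorem B.** *In this situation:*

1. *The map $\sigma\mapsto p_Z$ identifies $\mathrm{Stab}_\Lambda(X)$ with the universal cover of $\mathcal L(\mathbf n)$.*
2. *Every $\sigma\in\mathrm{Stab}_\Lambda(X)$ has the full support property.*
3. *If $F$ is $\sigma$-semistable, then $v(F)$ lies in the convex hull of $\{w\in\Sigma: Z(w)=Z(F)\}$.*

When the $H_j$ generate the ring of algebraic classes, this describes all of $\mathrm{Stab}(X)$. That holds for products of pairwise non-isogenous elliptic curves, and for very general polarized abelian varieties. In the latter case the roots of $p_Z$ give
$$\mathrm{Stab}(X)\cong\mathbb C\times\mathrm{Sym}^n\mathbb H .$$

For $k=1$, part (3) says
$$(H^n\mathrm{ch}_0,\,H^{n-1}\mathrm{ch}_1,\dots,\mathrm{ch}_n)(F)=\sum_{j=1}^n a_j\Big(1,t_j,\dots,\frac{t_j^n}{n!}\Big),\qquad a_j\,\frac{p_Z(t_j)}{Z(F)}\ge0 .$$
Here $t_1,\dots,t_n$ are the real points where $p_Z/Z(F)$ is real, and $t_j=\infty$ stands for the point class. Semihomogeneous bundles give the extremal cases. As explained in [L1], this is the Bogomolov inequality for $n=2$ and the inequality of [BMS] for $n=3$.

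Both theorems use an existence result that holds on every variety.

**Theorem C.** *Let $f:X\to\prod_{j=1}^k\mathbb P^{n_j}$ be finite, and let $h_j$ be the pulled-back hyperplane classes. Let $K$ be a compact set of complex numerical classes on $X$ with degree-zero part $1$. There is $R>0$ with the following property. If $u\in K$, and $\gamma$ is a polynomial such that $\gamma(\partial)\,x_1^{n_1}\cdots x_k^{n_k}$ has no zero on $\Delta_R^k$, then*
$$Z(F)=\int_X u\,\gamma(h_1,\dots,h_k)\,\mathrm{ch}(F)$$
*is the central charge of a point of $\mathrm{Stab}(X)$.*

For example, for any real divisor $B$ and ample divisor $H$, the charge $\int e^{-B-isH}\sqrt{\mathrm{td}_X}\,\mathrm{ch}$ occurs for all $s\gg0$.

**Corollary D.** *Li's conjecture [L1, Conjecture 1.1] holds for every polarized abelian variety and for $\mathbb P^n$.*

**Corollary E.** *Let $E$ have no complex multiplication. For every $n$, $\mathrm{Stab}(E^n)$ is a contractible open subset of the universal cover of $\mathcal U^+(n)$. It contains every point lying over $\mathcal U^+(n)\cap(V_1^\vee\otimes\dots\otimes V_n^\vee)_{\mathbb C}$, where $\mathbb R^{2n}=\bigoplus V_j$ is the splitting into coordinate symplectic planes.*

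For $n\ge4$ we do **not** prove that this open subset is the whole universal cover. That is the remaining part of Kontsevich's conjecture for $E^n$.

### Previous results

- Contractibility was known for curves [B1, M], abelian surfaces [B2, HMS], surfaces with finite Albanese morphism [FLZ, D, R], and abelian threefolds of Picard rank one [BMS, FLZ].
- Haiden and Sung [HS] identified a component of $\mathrm{Stab}(E^3)$ with the universal cover of $\mathcal U^+(3)$.
- The uniqueness in Theorem A was known for products of curves of positive genus [LMPSZ].
- Li's conjecture was known for abelian varieties and projective spaces of dimension at most three; see [L1, Remark 1.4].
- Stability conditions exist in all dimensions [Liu, L2, L+], and these have full support [C]. Exact large-volume charges were obtained for threefolds with trivial canonical bundle in [O].

To my knowledge, no component of the stability manifold of an abelian variety of dimension at least four had been determined or shown to be contractible.

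The main new steps are a Lipschitz estimate for fractional twists (§4), a uniqueness theorem that uses only the imaginary part of the central charge (§5), and an a priori support estimate derived from it (§6).

## 2. Background

All functors are derived. Through $\mathrm{ch}$, we identify $N(X)=K_{\rm num}(X)\otimes\mathbb R$ with the ring of real cycles modulo numerical equivalence. Let $\mathfrak n$ be its nilpotent ideal of rank-zero classes. All central charges are numerical.

Let $\sigma=(Z,\mathcal P)$ be a pre-stability condition. If $F$ has Harder–Narasimhan (HN) factors $F_j$ of phases $\phi_j$, write $\phi^\pm(F)$ for the extreme phases, and put
$$m_\lambda(F)=\sum|Z(F_j)|e^{\lambda\phi_j},\qquad m=m_0 .$$
For a second pre-stability condition $\tau$ and a line bundle $L$, put
$$d(\sigma,\tau)=\sup_{F,\pm}|\phi_\sigma^\pm(F)-\phi^\pm_\tau(F)|,\qquad \delta(\sigma,L)=\sup_{F,\pm}|\phi^\pm(F\otimes L)-\phi^\pm(F)| .$$

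For a quotient lattice $v:K_{\rm num}(X)\to\Lambda$, the space $\mathrm{Stab}_\Lambda(X)$ consists of those $\sigma$ for which $Z$ factors through $\Lambda$ and
$$c(\sigma)=\inf\{|Z(F)|/\|v(F)\| : F\text{ semistable}\}>0 .$$
A *stability condition* is a point of some $\mathrm{Stab}_\Lambda(X)$. We then say that its charge is *realized*. We use the following known results.

**(S1) Deformation** [B1, §§7–8; B2, §9]. The map $\sigma\mapsto Z$ is a local homeomorphism. Suppose $\varepsilon<1/8$, and $W:\Lambda\to\mathbb C$ satisfies $|W(F)-Z(F)|<\sin(\pi\varepsilon)|Z(F)|$ for all semistable $F$. Then $W$ is realized by some $\tau$ with $d(\sigma,\tau)\le\varepsilon$. Hence *a limit of realized charges with $c(\sigma)$ bounded below is realized.* The topology is induced by the generalized metric $\tilde d=\max(d,\sup_F|\log(m_\sigma(F)/m_\tau(F))|)$, so $c$ is continuous. Stability of a fixed object is an open condition.

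**(S2) Triangle inequality** [I]. For a triangle $F'\to F\to F''$, we have $m_\lambda(F)\le m_\lambda(F')+m_\lambda(F'')$.

**(S3) Invariance** [P, Theorem 3.5.1]. Stability conditions are invariant under $\mathrm{Pic}^0(X)$, and under translations if $X$ is abelian.

**(S4) Induction** [P, Corollary 2.2.2; L2, §3]. Let $\sigma$ be a stability condition on $X$.

- If $f:Y\to X$ is finite and $f_*\mathcal O_Y\otimes\mathcal P(\phi)\subset\mathcal P(\ge\phi)$ for all $\phi$, then $Z\circ f_*$ and the categories $\{F:f_*F\in\mathcal P(\phi)\}$ form a stability condition $f^\sharp\sigma$.
- If $f:X\to Y$ is finite and surjective and $f^*f_*\mathcal P(\phi)\subset\mathcal P(\le\phi)$ for all $\phi$, then $Z\circ f^*$ and the categories $\{F:f^*F\in\mathcal P(\phi)\}$ form a stability condition $f_\sharp\sigma$.

In both cases the defining functor preserves HN filtrations.

**(S5) Points** [FLZ]. If $X$ has finite Albanese morphism, all skyscraper sheaves $\mathcal O_x$ are stable of the same phase, for every stability condition. On an abelian variety, all simple semihomogeneous bundles are stable as well.

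**(S6) A starting point** [Liu; LMPSZ, Theorem 4.5]. On $E^n$, let $H_j$ be the fibre classes of the projections, and let $\Lambda$ be as in Theorem B. Then $-\int e^{-i\sum H_j}\mathrm{ch}$ is realized in $\mathrm{Stab}_\Lambda(E^n)$.

After Möbius transformations, $\mathcal L(\mathbf n)$ becomes the set of polynomials with no zero on the closed unit polydisc. So it is open, and $p(z)\mapsto p(rz)$ retracts it onto $\mathbb C^*$. In particular, the leading coefficient $\mathcal L(\mathbf n)\to\mathbb C^*$ is a homotopy equivalence. The minimum modulus principle gives:

**(L)** $\mathcal L(\mathbf n)$ is a connected component of the set of polynomials with no zero on the torus $(\partial\Delta)^k$.

## 3. Stability conditions that are nearly invariant under a twist

In this section $X$ is any variety of dimension $n$, and $L$ is an ample line bundle. Estimates like the following also appear in [ZL, §3].

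**Lemma 3.1.** *For each coherent sheaf $V$ there is a constant $k$ such that, for every $\sigma$ and $\delta=\delta(\sigma,L)$, we have $V\otimes\mathcal P(\phi)\subset\mathcal P(\ge\phi-k\delta)$. If $V$ is locally free, we may also require $V\otimes\mathcal P(\phi)\subset\mathcal P(\le\phi+k\delta)$.*

*Proof.* Resolve $V$ on the left by sums of powers of $L$, and keep the terms in degrees $-n,\dots,0$. Since $\mathrm{Ext}^{n+1}$ vanishes between sheaves, $V$ is a direct summand of this complex. This gives the first claim. The second follows by adjunction from the first for $V^\vee$. ∎

**Proposition 3.2.** *For each compact $K\subset\mathfrak n_{\mathbb C}$ there is $\delta_0>0$ with the following property. Let $\sigma$ be a pre-stability condition with $\delta(\sigma,L)<\delta_0$ and $Z(\mathcal O_x)\ne0$. Then $\sigma\in\mathrm{Stab}(X)$, and $w\mapsto Z((1+y)w)$ is realized in $\mathrm{Stab}(X)$ for every $y\in K$.*

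*Proof.* Let $\mathcal V\subset N(X)$ be the convex cone generated by vector bundles. It is closed under products. If $V$ is globally generated, the kernel of a surjection $\mathcal O^r\to V$ shows that $r-[V]\in\mathcal V$. Such $V$ span $N(X)$, so $1$ is an interior point of $\mathcal V$. For $y\in\mathfrak n$ we have $(1+y)^{1/l}\to1$ as $l\to\infty$. Hence $1+\mathfrak n\subset\mathcal V$.

Fix a basis $y_j$ of $\mathfrak n$ and a large number $M$. Write each $1\pm My_j$ as a positive combination of vector bundles, and apply Lemma 3.1 to these finitely many bundles. For small $\delta_0$ and every semistable $F$, both numbers
$$1\pm M\,Z(y_j\,\mathrm{ch}F)/Z(F)$$
then lie in the sector $|\arg|\le\pi/4$. It follows that $|Z(y_j\,\mathrm{ch}F)|\le|Z(F)|/M$.

Every nonzero $w\in N(X)$ has a multiple $yw$ equal to the point class. Thus $|Z(w)|+\sum_j|Z(y_jw)|$ is a norm on $N(X)$, and $\sigma$ has full support. If $M$ is large in terms of $K$, (S1) gives the last assertion. ∎

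## 4. Fractional twists

The next lemma extends a lemma of Li for products with a curve [L2, §2]. Its proof is in the style of Hacon's approach to generic vanishing [Hc].

**Lemma 4.1.** *Let $b:X\to B$ be a morphism to an abelian variety, and let $M$ be an ample line bundle on $B$. For every stability condition on $X$, we have $\phi^\pm(F\otimes b^*M)\ge\phi^\pm(F)$.*

*Proof.* It suffices to show that $\mathrm{Hom}(F,G\otimes b^*M^{-1})=0$ for $F\in\mathcal P(>\phi)$ and $G\in\mathcal P(\le\phi)$. Put $\mathcal K=b_*(F^\vee\otimes G)$. By (S3), $H^i(\mathcal K\otimes\alpha)=0$ for all $i\le0$ and $\alpha\in\mathrm{Pic}^0(B)$. So the derived fibres of the Fourier–Mukai transform $\widehat{\mathcal K}$ lie in degrees $\ge1$. Hence so does $\widehat{\mathcal K}$.

By Mukai's inversion theorem, $M^{-1}$ is the transform of a vector bundle $V$ placed in degree $0$. Therefore $R\Gamma(\mathcal K\otimes M^{-1})=R\Gamma(\widehat{\mathcal K}\otimes V)$ lies in degrees $\ge1$. ∎

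For the rest of §4 and in §5, the Albanese morphism $a:X\to A$ is finite, $n=\dim X$ and $g=\dim A$. Fix a symmetric very ample $L_A$ on $A$, and put $L=a^*L_A$ and $H=c_1(L)$. We allow any quotient lattice $\Lambda$ such that multiplication by $H$ descends to $\Lambda_{\mathbb R}$. This includes $K_{\rm num}(X)$. It also includes the lattices of Theorem B, with $H$ a suitable multiple of any positive integral combination of the $H_j$.

Let $\rho:X_N\to X$ be the connected étale cover obtained by base change from $[N]:A\to A$. Let $L_N$ be the pull-back of $L_A$ under the other projection $X_N\to A$. It is ample and globally generated, and $\rho^*L=L_N^{N^2}$. For $t=b/N^2$ put
$$M_t=\rho_*L_N^b,\qquad\text{so that}\quad \mathrm{ch}\,M_t=N^{2g}e^{tH}.$$

Let $\sigma\in\mathrm{Stab}_\Lambda(X)$. The sheaf $\rho_*\mathcal O$ is a sum of elements of $\mathrm{Pic}^0(X)$, so $\rho^\sharp\sigma$ exists. Its twists by powers of $L_N$ are invariant under the deck group by (S3), so they descend to $X$ by (S4). We obtain $\sigma^t\in\mathrm{Stab}_\Lambda(X)$ with
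$$Z^t(w)=Z(e^{tH}w),\qquad \phi_t^\pm(F)=\phi^\pm(F\otimes M_t),\qquad m^t_\lambda(F)=N^{-2g}m_\lambda(F\otimes M_t).$$
Replacing $(b,N)$ by $(bl^2,Nl)$ replaces $M_t$ by a sum of its twists by $\mathrm{Pic}^0(X)$. So $\sigma^t$ depends only on $t\in\mathbb Q$, and $\sigma^0=\sigma$. By Lemma 4.1 on $X_N$, the functions $\phi_t^\pm(F)$ are nondecreasing in $t$.

**Proposition 4.2.** *There is a constant $C$ with $d(\sigma,\sigma^t)\le Ct$ for all $t\in\mathbb Q\cap[0,1]$.*

*Proof. Step 1: for fixed $F$ and $\lambda$, the function $t\mapsto m_\lambda^t(F)$ is Lipschitz on $\mathbb Q\cap[0,1]$.*

Choose $i_0$ with $L^{i_0}\otimes\omega_X^{-1}$ ample, and put $\mathcal G=\bigoplus_{i=i_0}^{i_0+n}L^i$. This is the pull-back of a generator under a finite map to $\mathbb P^n$. So $\mathcal G\boxtimes\mathcal G$ generates $D^b(X\times X)$ as a thick subcategory [BV].

Consider the kernels $\mathcal K$ for which there is a constant $C_{\mathcal K}$ with
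$$m_\lambda(\Phi_{\mathcal K}(Q))\le C_{\mathcal K}\sum_l e^{-\lambda l}h^l(\mathcal G\otimes Q)\quad\text{for all }Q\in D^b(X).$$
By (S2) they form a thick subcategory, and it contains $\mathcal G\boxtimes\mathcal G$. So such a bound holds for the functor $Q\mapsto F\otimes Q$.

Write $s<t$ with a common denominator $N^2$. A nonzero section of a power of $L_N$ gives an exact sequence $0\to M_s\to M_t\to Q\to0$. By Kodaira vanishing on $X_N$, the sheaves $\mathcal G\otimes M_s$ and $\mathcal G\otimes M_t$ have no higher cohomology. So neither does $\mathcal G\otimes Q$, and Riemann–Roch gives $h^0(\mathcal G\otimes Q)=O(N^{2g}(t-s))$. Tensor the sequence with $F$ and apply (S2) to finish Step 1.

*Step 2: the logarithmic Lipschitz constant is independent of $F$.*

There is $c>0$ with $c(\sigma^t)\ge c$ for all rational $t\in[0,1]$. For $0\ne w\in\Lambda$, the set
$$\{t\in[0,1]:|Z^t(w)|\ge c\|w\|\}$$
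is a finite union of closed intervals. On it we have $|\frac d{dt}\log Z^t(w)|\le C$, with $C$ independent of $w$.

Fix $F\neq0$. By Step 1 its masses $m^t(F)$ are bounded. So the number and the classes of its $\sigma^t$-HN factors range over a finite set. Their phases are bounded, by monotonicity. The graph of $\log m_\lambda^t(F)$ therefore lies in finitely many graphs of functions
$$\log\sum_j|Z^t(w_j)|e^{\lambda\theta_j(t)},$$
each defined on a closed interval as above, with $\pi\theta_j$ a continuous branch of $\arg Z^t(w_j)$. Each of these functions is $C(1+|\lambda|)$-Lipschitz.

By Step 1, $\log m^t_\lambda(F)$ extends continuously to $[0,1]$. Its graph stays in the same finite union of closed graphs. Each of its points shares one of these graphs with every sufficiently close point. Hence $\log m^t_\lambda(F)$ is itself $C(1+|\lambda|)$-Lipschitz.

Finally, $\lambda^{-1}\log m_\lambda^t(F)\to\phi_t^\pm(F)$ as $\lambda\to\pm\infty$. So $\phi_t^\pm(F)$ is $C$-Lipschitz. ∎

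**Proposition 4.3.** *If $Z$ is realized in $\mathrm{Stab}_\Lambda(X)$, then so is $Z_s(w)=Z(e^{-isH}w)$ for every $s\ge0$.*

*Proof.* Let $(W,\mathcal Q)\in\mathrm{Stab}_\Lambda(X)$ and $0\neq F\in\mathcal Q(\phi)$. For small rational $t>0$, monotonicity and Proposition 4.2 give $F\otimes M_t\in\mathcal Q[\phi,\phi+Ct]$. Differentiating its charge at $t=0$, we obtain
$$\operatorname{Im}\frac{W(H\,\mathrm{ch}F)}{W(F)}\ge0. \tag{1}$$

Let $\sigma$ realize $Z$, and fix $S>0$. Suppose that $\tau$ realizes $Z_s$ for some $s\in[0,S]$, with $c(\tau)\ge c(\sigma)/2$. The implied constants below depend only on $\sigma$ and $S$.

For small $h>0$, (S1) gives $\tau'$ realizing $Z_{s+h}$ with $d(\tau,\tau')=O(h)$. By (1), every $\tau$-semistable $F$ satisfies
$$|Z_{s+h}(F)|\ge(1-O(h^2))|Z_s(F)|.$$
Let $G$ be $\tau'$-semistable, with $\tau$-HN factors $F_j$. The numbers $Z_{s+h}(F_j)$ lie in a sector of width $O(h)$, so
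$$|Z_{s+h}(G)|\ge(1-O(h^2))\sum|Z_s(F_j)|\ge(1-O(h^2))\,c(\tau)\|v(G)\| .$$
Thus $c(\tau')\ge(1-O(h^2))c(\tau)$. Take $h=S/l$ with $l$ large. Starting from $\sigma$, we can repeat this step $l$ times with $c$ staying above $c(\sigma)/2$. ∎

## 5. Uniqueness

The induction over a flag below adapts arguments of [LMPSZ] and [L1]. Proposition 4.2 makes it available for every stability condition.

**Theorem 5.1.** *Let $\sigma=(Z,\mathcal P)$ and $\tau=(W,\mathcal Q)$ lie in $\mathrm{Stab}_\Lambda(X)$. Suppose that $\operatorname{Im}Z=\operatorname{Im}W=:B$ and $|\phi_\sigma(\mathcal O_x)-\phi_\tau(\mathcal O_x)|<1$.*

*(a) If $B$ is injective on $\Lambda$, then $\mathcal P(>0)=\mathcal Q(>0)$.*

*(b) In all cases, $\mathcal P(0)=\mathcal Q(0)$.*

*(c) If $Z=W$, then $\sigma=\tau$.*

*Proof.* (a) No semistable object has integer phase. This remains true for all the induced stability conditions below. After a common shift, points have phase in $(0,1)$ for both $\sigma$ and $\tau$.

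For an object $G$ on $X_N$, the object $\rho^*\rho_*G$ is the sum of the deck translates of $G$. It follows that $\delta(\rho^\sharp\sigma,L_N)\le d(\sigma,\sigma^{1/N^2})$. By Proposition 4.2, we may choose $N$ so that this is less than $1$, and likewise for $\tau$.

Choose a flag $X_N=Y_n\supset\dots\supset Y_0$, in which each $Y_{l-1}$ is a smooth divisor in $Y_l$ cut out by a section of $L_N$. The triangle $F\otimes L_N^{-1}\to F\to F\otimes\mathcal O_{Y_{l-1}}$ and (S4) show that both stability conditions restrict successively to every $Y_l$. The bound on $\delta$ is inherited at each step.

We prove $\mathcal P(>0)=\mathcal Q(>0)$ on $Y_l$ by induction on $l$. It is clear on the finite set $Y_0$. Write $j:D=Y_{l-1}\to Y=Y_l$. We first claim that
$$\mathrm{Hom}(F,G)=0\qquad\text{for }F\in\mathcal Q(>0),\ G\in\mathcal P(<-1). \tag{2}$$

We have $j^*F\in\mathcal Q(>0)$. For $r\ge0$, Lemma 4.1 gives $G(-rD)\in\mathcal P(<-1)$, and hence $j^*G(-rD)\in\mathcal P(<0)$. By induction, $\mathrm{Hom}(F,j_*j^*G(-rD))=0$. So all the maps
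$$\mathrm{Hom}(F,G(-(r+1)D))\to\mathrm{Hom}(F,G(-rD))$$
are surjective.

By Serre duality, $\mathrm{Hom}(F,G(-rD))^*=H^0(\mathcal K(rD))$, where $\mathcal K=G^\vee\otimes F\otimes\omega_Y[l]$. The derived fibre of $\mathcal K$ at $y$ is
$$R\mathrm{Hom}(\mathcal O_y,G)^*\otimes R\mathrm{Hom}(F,\mathcal O_y)^*.$$
It lies in degrees $\le-2$, because $\mathcal O_y$ has phase in $(0,1)$ for both slicings. So $\mathcal K$ lies in degrees $\le-2$. Serre vanishing gives $H^0(\mathcal K(rD))=0$ for $r\gg0$, which proves (2).

By (2), $\mathcal Q(>0)\subset\mathcal P(>-1)$ and $\mathcal P(<0)\subset\mathcal Q(<1)$. By symmetry, $\mathcal Q(<-1)\subset\mathcal P(<0)$.

Now let $G\in\mathcal P(<0)$. Take a triangle $F\to G\to G'$ with $F\in\mathcal Q(>0)$ and $G'\in\mathcal Q(<0)$. Then $G'[-1]\in\mathcal P(<0)$, so $F\in\mathcal P(<0)$. Therefore $F\in\mathcal P(-1,0)\cap\mathcal Q(0,1)$. If $F$ were nonzero, $B(F)$ would be both negative and positive. So $\mathcal P(<0)\subset\mathcal Q(<0)$, and symmetry gives equality. This completes the induction. The statement on $X$ follows, since $\rho^*$ preserves phases.

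(b) It suffices to treat a stable $F\in\mathcal P(0)$. Choose real functionals $\beta_l\to0$ with $B+\beta_l$ injective on $\Lambda$ and $\beta_l(F)>0$. Deform $\sigma$ and $\tau$ to $\sigma_l$ and $\tau_l$ by adding $i\beta_l$ to their charges.

For large $l$, the object $F$ is $\sigma_l$-stable of positive phase. By (a), $\phi^-_{\tau_l}(F)>0$. Hence $\phi_\tau^-(F)\ge0$. Choosing $\beta_l(F)<0$ instead gives $\phi^+_\tau(F)\le0$. So $F\in\mathcal Q(0)$. The reverse inclusion is symmetric.

(c) Apply (b) to all simultaneous rotations of $\sigma$ and $\tau$. ∎

Combining (c) with (S1) and the $\mathbb C$-action gives:

**Corollary 5.2.** *The map $\sigma\mapsto(Z,\phi_\sigma(\mathcal O_x))$ is an open embedding into $\{(Z,\phi):Z(\mathcal O_x)\in\mathbb R_{>0}e^{i\pi\phi}\}$. Thus $\mathrm{Stab}_\Lambda(X)\cong\mathbb C\times\mathcal D$, where $\mathcal D$ is the set of realized charges with $Z(\mathcal O_x)=1$. The map $\sigma\mapsto Z$ is a covering of its image, with deck group generated by $[2]$.*

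## 6. Products of elliptic curves

Let $E$ be an elliptic curve. Equip $E^n$ with the fibre classes $H_j$ and the lattice $\Lambda=\Lambda_n$ of (S6). Write $\mathcal L_n=\mathcal L(1,\dots,1)$. We call $p_Z$ realized when $Z$ is.

**Theorem 6.1.** *Every $p\in\mathcal L_n$ is realized in $\mathrm{Stab}_\Lambda(E^n)$.*

*Proof.* The case $n=1$ is classical [B1]. We use induction on $n$. Put $Y=E^{n-1}$ and $x'=(x_1,\dots,x_{n-1})$.

*Step 1: $g(x')(x_n-i)$ is realized for every $g\in\mathcal L_{n-1}$.*

The set of such $g$ is open, and it is nonempty by (S6). We show that it is closed in the connected set $\mathcal L_{n-1}$.

Let $\iota:Y\times\{0\}\to Y\times E$. Write $v(F)=(r,e)$, with $r=v(\iota^*F)$ and $e=v(\mathrm{pr}_{Y*}F)$ in $\Lambda_{n-1}$. If $Z'$ is the charge of $g$, the charge in question is $Z=Z'(e)-iZ'(r)$. Suppose that $\sigma$ realizes it.

Let $T$ be tensoring by $\mathcal O(Y\times\{0\})$, and let $\Phi$ be the Fourier–Mukai transform in the last factor. Put $T'=\Phi T\Phi^{-1}$ and $S=TT'T$. On classes,
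$$T(r,e)=(r,e+r),\qquad\Phi(r,e)=(e,-r),\qquad S(r,e)=(-e,r).$$
Thus $Z\circ S=iZ$. By Corollary 5.2, $S$ raises all phases by one constant $\kappa\in\frac12+2\mathbb Z$.

We have $S(\mathcal O_x)=M[1]$, where $M$ is a degree-zero line bundle on the curve $\{y\}\times E$ through $x$. There are nonzero maps $M\to\mathcal O_x$ and $\mathcal O_x\to M[1]$. So $0\le\kappa\le1$, and $\kappa=\frac12$.

By Lemma 4.1, $T$ does not lower phases in any stability condition. The same then holds for its conjugate $T'$. Hence, for all $F$,
$$\phi^\pm(F)\le\phi^\pm(TF)\le\phi^\pm(SF)=\phi^\pm(F)+\tfrac12. \tag{3}$$

For semistable $F$, put $w(F)=Z'(r)/Z(F)$. Then $Z(T^{\pm1}F)=(1\pm w(F))Z(F)$. So (3) gives $|\operatorname{Re}w(F)|\le1$ and $\operatorname{Im}w(F)\ge0$. Since $w(SF)=i-w(F)$, we also get $\operatorname{Im}w(F)\le1$. Thus $|w(F)|\le2$.

By (3) again, $m(T^{-1}F)\le\sqrt2\,|Z(T^{-1}F)|\le5|Z(F)|$. Then (S2) gives $m(\iota_*\iota^*F)\le6|Z(F)|$.

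By (3) and (S4), $\iota^\sharp\sigma$ exists. It lies in $\mathrm{Stab}_{\Lambda_{n-1}}(Y)$ and has charge $Z'$. Applying the last estimate to $F$ and to $SF$, we find
$$c(\iota^\sharp\sigma)\max(\|r\|,\|e\|)\le6|Z(F)| .$$
By induction and Corollary 5.2, $c(\iota^\sharp\sigma)$ is the value at $g$ of a positive continuous function on all of $\mathcal L_{n-1}$. Closedness now follows from (S1).

*Step 2: the imaginary part of any $p\in\mathcal L_n$ is the imaginary part of a polynomial from Step 1.*

Let $q=\operatorname{Im}p$, taken coefficientwise. We claim that $q(x',-i)\in\mathcal L_{n-1}$.

Let $\bar p$ have the conjugate coefficients. The function $u=\bar p/p$ is holomorphic near $\Delta^n$ and has modulus one on the torus. So $|u|\le1$ on $\Delta^n$. Suppose $q(x',-i)=0$ with $x'\in\Delta^{n-1}$. Then $u(x',-i)=1$. By the maximum principle, we can move the interior coordinates of $x'$ to $\partial\Delta$ without changing this value, and then $u(x',\cdot)\equiv1$. So $p(x',\cdot)$ is a real linear form, and it vanishes somewhere on $\partial\Delta$. This contradiction proves the claim.

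Put
$$\widehat p=-q(x',-i)(x_n-i).$$
It is realized by Step 1. Expanding $q=q_0(x')+x_nq_1(x')$ shows that $\operatorname{Im}\widehat p=\operatorname{Im}p$.

The coefficient of $x_1\cdots x_{n-1}$ in $p$ has the form $b(x_n-z)$ with $\operatorname{Im}z>0$. The leading coefficient of $\widehat p$ is then $\widehat b=\operatorname{Im}(bz)+i\operatorname{Im}b$. The ratio $\widehat b/b$ is never a negative real number: the two imaginary parts agree, and $\widehat b=b\operatorname{Im}z$ when $b$ is real.

*Step 3: the realized polynomials form a closed subset of $\mathcal L_n$.*

Let $p_\infty\in\mathcal L_n$ be a limit of realized polynomials, and let $K\subset\mathcal L_n$ be a compact ball around it. Choose a continuous argument $\pi\psi(p)$ of the leading coefficient on $K$.

For $(p,\theta)\in K\times[-2,2]$, let $\tau_{p,\theta}$ be the stability condition that realizes $\widehat{e^{-i\pi\theta}p}$ and whose point phase differs from $\psi(p)-\theta$ by less than $1$. By Step 2 and Corollary 5.2, it exists, is unique, and depends continuously on $(p,\theta)$. By compactness there are $c_0>0$ and $0<\eta<1$ with
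$$c(\tau_{p,\theta})\ge c_0,\qquad \tilde d(\tau_{p,\theta},\tau_{p,\theta'})<\tfrac14\ \text{ whenever }|\theta-\theta'|<\eta .$$

Let $p\in K$ be realized by $\sigma=(Z,\mathcal P)$ with point phase $\psi(p)$, and suppose that $Z$ is injective on $\Lambda$. Such $p$ accumulate at $p_\infty$. Call $\theta$ *good* if $\operatorname{Im}(e^{-i\pi\theta}Z)$ is injective on $\Lambda$. All but countably many $\theta$ are good. For good $\theta$, Theorem 5.1(a) gives
$$\mathcal P(>\theta)=\mathcal P_{\tau_{p,\theta}}(>0). \tag{4}$$

Let $0\ne F\in\mathcal P(\phi)$ with $0<\phi\le1$. Choose good numbers
$$\theta_0<\phi-1<\theta_1<\dots<\theta_{l-1}<\phi<\theta_l$$
with gaps less than $\eta$ and with $l$ bounded in terms of $\eta$. Put $\tau_j=\tau_{p,\theta_j}$. Let $\mu_j$ be the total mass of the $\tau_j$-HN factors of $F$ of phase $>\frac12$. Let $\mu_j'$ be the same for phase $>\frac14$. By (4):

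- $F\in\mathcal P_{\tau_0}(>1)$, so $\mu_0=m_{\tau_0}(F)\ge c_0\|v(F)\|$.
- $F\in\mathcal P_{\tau_l}(\le0)$, so $\mu_l'=0$.
- For $0<j<l$, we have $F\in\mathcal P_{\tau_j}(0,1)$. The charges of its HN factors have positive imaginary parts, with sum at most $|Z(F)|$. So $\mu_j'\le\mu_j+\sqrt2\,|Z(F)|$.

Let $F'\to F\to F''$ be the $\tau_j$-truncation at phase $\frac14$. Then $F''\in\mathcal P_{\tau_{j-1}}(\le\frac12)$. So $F$ and $F'$ have the same $\tau_{j-1}$-HN factors of phase $>\frac12$. Hence
$$\mu_{j-1}\le m_{\tau_{j-1}}(F')\le2m_{\tau_j}(F')=2\mu_j' .$$
Together these inequalities give $c_0\|v(F)\|\le2^{l+2}|Z(F)|$. So $c(\sigma)$ is bounded below independently of $p$, and $p_\infty$ is realized by (S1).

The realized set is thus open, closed and nonempty in the connected set $\mathcal L_n$. ∎

**Proposition 6.2.** *Let $X$ and $\Lambda$ be as in Theorem B, and suppose that all of $\mathcal L(\mathbf n)$ is realized. Then Theorem B(3) holds for every $\sigma$ with $p_Z\in\mathcal L(\mathbf n)$.*

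*Proof.* Using the $\mathbb C$-action, assume that $F\in\mathcal P(0)$ and $Z(F)=1$. The set $\Sigma$ is a union of real lines indexed by the torus $(\partial\Delta)^k$. The charge $Z$ vanishes on the line over $x$ exactly when $p_Z(x)=0$. So $\Sigma_1=\Sigma\cap Z^{-1}(1)$ is compact.

Suppose that $v(F)$ is not in the convex hull of $\Sigma_1$. Separating them inside the hyperplane $\operatorname{Re}Z=1$ gives a real linear form $\ell$ with $\ell(F)=-1$ and $\ell>0$ on $\Sigma_1$.

For $0\le s\le1$, the charge $Z+s\ell$ has no zero on $\Sigma\setminus\{0\}$. By (L), its polynomial lies in $\mathcal L(\mathbf n)$. Lift this path to $\sigma_s$, starting at $\sigma$. The imaginary part of the charge is constant, so the point phase changes by less than $1$. By Theorem 5.1(b), $F$ is $\sigma_1$-semistable. But its charge for $\sigma_1$ is zero, a contradiction. ∎

**Corollary 6.3.** *Let $\sigma\in\mathrm{Stab}_\Lambda(E^n)$, and suppose that $p_Z$ has no zero on $\prod_j\Delta_{R_j}$, where all $R_j\ge0$. If $R_j>8$, then $\delta(\sigma,\mathcal O(H_j))\le1/R_j$.*

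*Proof.* The polynomial $p_Z$ is affine in $x_j$. If the other variables are real, its zero (if any) has imaginary part greater than $R_j$. So $|\partial_jp_Z|\le|p_Z|/R_j$ on $\mathbb R^n$. This means that $|Z(H_jw)|\le|Z(w)|/R_j$ on $\Sigma$. By Proposition 6.2, the same inequality holds for semistable classes.

By (S1), the charge $w\mapsto Z((1+H_j)w)$ is realized by some $\tau$ with $d(\sigma,\tau)\le1/R_j$. By Theorem 5.1(c), $\tau$ is the stability condition whose phases are $\phi_\sigma^\pm(F\otimes\mathcal O(H_j))$. ∎

## 7. Proof of Theorem C

We first apply Li's descent [L2] to the stability conditions just constructed. Let $\mathbb P=\prod_j\mathbb P^{n_j}$, with hyperplane classes $h_j$. The charge $Z=\int_{\mathbb P}\gamma(h)\,\mathrm{ch}$ has polynomial
$$p(x)=Z(e^{\sum x_jh_j})=\gamma(\partial)\prod_j x_j^{n_j}/n_j! .$$

**Proposition 7.1.** *Suppose that $p$ has no zero on $\prod_j\Delta_{R_j}$, where all $R_j\ge0$. Then $Z$ is realized by some $\sigma\in\mathrm{Stab}(\mathbb P)$, and $\delta(\sigma,\mathcal O(h_j))\le n_j/R_j$ whenever $R_j>4$.*

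*Proof.* Let $\pi:A=\prod_jE^{n_j}\to\mathbb P$ be the quotient by $\Gamma=\prod_j(\pm1)^{n_j}\rtimes S_{n_j}$. If $H_{ja}$ are the fibre classes on $A$, then $\pi^*h_j=2\sum_aH_{ja}$. Put
$$Z_A=|\Gamma|^{-1}\int_A\gamma(\pi^*h)\,\mathrm{ch},\qquad\text{so that}\quad Z_A\circ\pi^*=Z .$$
The polynomial $p_A$ of $Z_A$ is multi-affine and symmetric in each block of variables. Setting $x_{ja}=2x_j$ gives $p(x)$.

The Grace–Walsh–Szegő theorem [RS, §3.4] says that a symmetric multi-affine polynomial with a zero on a power of a closed disc also has a zero on its diagonal. Apply it to one block at a time, after a Möbius transformation. It shows that $p_A$ has no zero on $\prod_j\Delta_{2R_j}^{n_j}$. By Theorem 6.1, $Z_A$ is realized by some $\sigma_A$. By Theorem 5.1(c), $\sigma_A$ is $\Gamma$-invariant.

For any $F$, the object $\pi^*\pi_*F$ is an iterated extension of objects $w^*F\otimes M^{-1}$. Here $w\in\Gamma$, and $M$ is an exterior product of line bundles of degree $\ge0$. For the quotient $(\mathbb P^1)^{n_j}\to\mathbb P^{n_j}$, this is the filtration of the fibre product given in [L2, §4]. For the double cover $E\to\mathbb P^1$, it comes from
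$$0\to\mathcal O_{\mathrm{graph}(-1)}(-E[2])\to\mathcal O_{E\times_{\mathbb P^1}E}\to\mathcal O_{\rm diagonal}\to0 .$$
Taking products and composing gives the statement for $\pi$.

By Lemma 4.1 and (S3), it follows that $\pi^*\pi_*\mathcal P(\phi)\subset\mathcal P(\le\phi)$. So $\sigma=\pi_\sharp\sigma_A$ exists. It has full support, because $v\circ\pi^*$ is injective on $K_{\rm num}(\mathbb P)$. Corollary 6.3 gives $\delta(\sigma,\mathcal O(h_j))\le 2n_j/(2R_j)$. ∎

*Proof of Theorem C.* Choose a closed embedding $f_0:X\to\mathbb P^{n_0}$, and consider
$$\iota=(f_0,f):X\hookrightarrow\mathbb P=\mathbb P^{n_0}\times\prod_{j\ge1}\mathbb P^{n_j}.$$
We use a large fixed volume $R_0$ on the first factor, and a much larger volume $R$ on the others.

Let $R\ge R_0>4$, and let $\gamma$ satisfy the hypothesis of the theorem. Put $|\mathbf n|=n_1+\dots+n_k$. Apply Proposition 7.1 to $e^{-2iR_0h_0}\gamma(h)$. This gives $\sigma\in\mathrm{Stab}(\mathbb P)$ with
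$$\delta(\sigma,\mathcal O(1,\dots,1))\le(n_0+|\mathbf n|)/R_0 .$$
Apply Lemma 3.1 to the ideal sheaf $\mathcal I_X$. It lets us fix $R_0$, independently of $R$ and $\gamma$, so that $\mathcal I_X\otimes\mathcal P(\phi)\subset\mathcal P(\ge\phi-1)$. Then $\iota_*\mathcal O_X\otimes\mathcal P(\phi)\subset\mathcal P(\ge\phi)$, so $\iota^\sharp\sigma$ exists.

By Grothendieck–Riemann–Roch, its charge is
$$\int_Xu_0\,\gamma(h)\,\mathrm{ch},\qquad u_0=e^{-2iR_0h_0}\,\mathrm{td}(N_{X/\mathbb P})^{-1}.$$
The class $u_0$ is independent of $R$ and $\gamma$. The charge of a point is $\gamma(0)$, which is nonzero because $\infty\in\Delta_R$.

The line bundle $L=f^*\mathcal O(1,\dots,1)$ is ample, and $\delta(\iota^\sharp\sigma,L)\le|\mathbf n|/R$. For large $R$, Proposition 3.2 applies to the compact set $u_0^{-1}K-1\subset\mathfrak n_{\mathbb C}$. This proves the theorem. ∎

## 8. Proofs of the remaining results

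*Proof of Theorem A.* Uniqueness is Theorem 5.1(c). By Corollary 5.2, it remains to show that $\mathcal D$ is contractible. Writing $Z=\int u\,\mathrm{ch}$, we regard $\mathcal D$ as an open subset of the affine space $1+\mathfrak n_{\mathbb C}$.

The line bundle $L$ of §4 is ample and globally generated, so it is pulled back along a finite map $X\to\mathbb P^n$. Apply Theorem C to $\gamma=e^{-ish}$, truncated at degree $n$, for which $\gamma(\partial)x^n=(x-is)^n$. It shows that every compact $K'\subset1+\mathfrak n_{\mathbb C}$ satisfies $e^{-isH}K'\subset\mathcal D$ for $s\gg0$. In particular, $\mathcal D$ is nonempty.

Let $K\subset\mathcal D$ be compact. By Proposition 4.3, the homotopy $u\mapsto e^{-isH}u$, $s\ge0$, keeps $K$ inside $\mathcal D$. For large $s$, it carries $K$ into the convex set $e^{-isH}\mathrm{conv}(K)\subset\mathcal D$. So the inclusion of every compact subset of $\mathcal D$ is null-homotopic. Thus $\mathcal D$ is connected and has trivial homotopy groups. It is contractible by Whitehead's theorem. ∎

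*Proof of Theorem B.* Rescaling the $H_j$ by positive integers does not change the statement. So we may assume that $H_j$ is the pull-back of the hyperplane class under $X\to X_j\to\mathbb P^{n_j}$, with the second map finite.

Let $p\in\mathcal L(\mathbf n)$, and let $R$ be given by Theorem C for $K=\{1\}$. For a large integer $l$, the polynomial $p(x/l^2)$ has no zero on $\Delta_R^k$. So it is realized by some $\sigma\in\mathrm{Stab}(X)$. By (S3) and (S4), $[l]_\sharp\sigma$ exists. It has full support, because $[l]^*$ is invertible on $N(X)$. Its polynomial is $p$, because $[l]^*H_j=l^2H_j$. Thus all of $\mathcal L(\mathbf n)$ is realized, with full support.

Conversely, let $Z$ be realized in $\mathrm{Stab}_\Lambda(X)$. For each $b\in\mathbb Q^k$, Mukai's construction [Mu] gives a simple semihomogeneous bundle whose Chern character is a multiple of $e^{\sum b_jH_j}$. By (S5), no realized charge vanishes on it. Apply this to the charges of Proposition 4.3, with $H$ a multiple of $\sum a_jH_j$. We obtain
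$$p_Z(b-isa)\ne0\qquad\text{for all }b\in\mathbb Q^k,\ a\in\mathbb Z_{>0}^k,\ s\ge0 .$$
These points are dense in $\Delta^k$. If $p_Z$ had a zero on $\Delta^k$, an arbitrarily small perturbation of it would vanish at one of them. This is impossible, because the realized set is open. Hence $p_Z\in\mathcal L(\mathbf n)$.

The leading coefficient of $p_Z$ is a fixed positive multiple of $Z(\mathcal O_x)$, and it defines a homotopy equivalence $\mathcal L(\mathbf n)\to\mathbb C^*$. So Corollary 5.2 gives (1). It also shows that every $\sigma$ is an even shift of one constructed above, which gives (2). Part (3) is Proposition 6.2. ∎

*Proof of Corollary D.* Li's conjecture asks for a family in $\mathrm{Stab}_\Lambda(X)$, with $k=1$, that is invariant under $\otimes\mathcal O(H)$ and maps homeomorphically onto an explicit set of charges. That set is defined by interlacing of the roots of $\operatorname{Re}p_Z$ and $\operatorname{Im}p_Z$. By the Hermite–Biehler theorem, it is the part of $\mathcal L(n)$ where the leading coefficient has argument in $[0,\pi)$.

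For an abelian variety, take the stability conditions of Theorem B with point phase in $[0,1)$. For $\mathbb P^n$, take the conditions $\pi_\sharp\sigma_A$ of Proposition 7.1 for which $\sigma_A$ has point phase in $[0,1)$. Continuity and invariance under twisting follow from Corollary 5.2, since $\pi_\sharp$ commutes with twists and does not increase distances. ∎

*Proof of Corollary E.* We use the mirror identification $N(E^n)\cong\Lambda^n_{\rm pr}\mathbb R^{2n}$; see [HS, §2]. Divisor classes $D$ correspond to symmetric matrices, and $e^D$ corresponds to the Plücker vector of the graph of $D$. The orientation is chosen so that $\int e^{-i\sum H_j}\mathrm{ch}$ lies in $\mathcal U^+(n)$.

Rational graphs are dense among Lagrangian subspaces. So (S5) and the support property show that a realized charge vanishes on no Lagrangian subspace, as in [H, §4.1]. Since $\mathrm{Stab}(E^n)$ is connected, all realized charges lie in $\mathcal U^+(n)$.

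By [H, §2.3], $\mathcal U^+(n)$ retracts onto the nonzero $(n,0)$-forms, by rescaling the components of each type. So $Z\mapsto Z(\mathcal O_x)$ is a homotopy equivalence $\mathcal U^+(n)\to\mathbb C^*$. Corollary 5.2 therefore embeds $\mathrm{Stab}(E^n)$ as an open subset of the universal cover. It is contractible by Theorem A.

The forms in $(V_1^\vee\otimes\dots\otimes V_n^\vee)_{\mathbb C}$ are exactly the charges that factor through $\Lambda_n$. For the product complex structure, the retraction preserves this subspace. By (L), every form in this subspace that lies in $\mathcal U^+(n)$ has its polynomial in $\mathcal L_n$. It is realized by Theorem B. ∎
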